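\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ed}{\mathcal{E}^\dagger}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Od}{\mathcal{O}^\dagger}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Recognizing unit-root $F$-isocrystals of geometric origin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A lisse $p$-adic sheaf in characteristic $p$ is called geometric if it is the unit-root part of an overconvergent $F$-isocrystal. Kramer-Miller and Tsuzuki asked which sheaves are geometric, and Tsuzuki asked how to recover the $F$-isocrystal from the sheaf. We answer both questions, in every rank and every dimension, over any perfect field. An irreducible sheaf is geometric if and only if one of its nonzero logarithmic differential forms is holonomic over the overconvergent functions. In that case the derivatives of the logarithmic forms span the dual of the $F$-isocrystal. Over $k((t))$ we obtain a numerical criterion: a Galois representation is geometric if and only if, after a finite extension, certain canonical lattices attached to its reductions modulo $p^n$ have a bounded number of generators. We also show that geometric sheaves on curves cannot be recognized from their ramification, and that they satisfy no local-global principle.
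\end{abstract}

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth connected variety of positive dimension over a perfect field $k$ of characteristic $p$. A family of ordinary elliptic curves over $X$ has a $p$-adic \'etale $H^1$ of rank one and a crystalline $H^1$ of rank two. The first is the unit-root part of the second. More generally, an overconvergent $F$-isocrystal $M$ with nonnegative slopes has a unit-root part $M^{unit}$ over a dense open subset of $X$, and $M^{unit}$ corresponds to a lisse $p$-adic sheaf.

\begin{definition}\label{def: geometric}
A lisse $\Q_p$-sheaf $V$ on $X$ is \emph{geometric} if, on a dense open subset, it corresponds to $M^{unit}$ for an overconvergent $F$-isocrystal $M$ with nonnegative slopes. We use the same word for representations of the Galois group of $k((t))$.
\end{definition}

Geometric sheaves are known to be special. Their $L$-functions are meromorphic, by Wan's proof of Dwork's conjecture \cite{Wan}. In rank one, Kramer-Miller \cite{KM} bounded their ramification breaks, and showed that the breaks follow an eventually periodic law when $M$ is irreducible with integral slopes. These are necessary conditions. In \cite[\S1.1]{KM} he raised the harder problem of deciding which sheaves are geometric.

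The minimal slope theorem of Tsuzuki \cite{Ts} and D'Addezio \cite{DA} makes the problem sharper. It says that an irreducible $M$ with smallest slope zero is determined by $M^{unit}$. The proofs compare two given $F$-isocrystals, and do not build one from the sheaf. Accordingly, Tsuzuki \cite[\S1.4]{Ts} asked for the essential image of $M\mapsto M^{unit}$, and for a direct way to recover $M$, or even its rank, from $M^{unit}$.

In this article we answer these questions. To every $p$-adic sheaf $V$ we attach a module with connection $H(V)$ over the overconvergent functions. It has finite rank exactly when $V$ is geometric, and then its dual is the required $F$-isocrystal.

\subsection{Recognition results}

\subsubsection{Local results}
Let $F=k((t))$, let $W=W(k)$ and let $S=W[[t]]$. Let $V$ be a $p$-adic representation of the absolute Galois group $G_F$, and let $T\subset V$ be a stable lattice. The dual of $T/p^nT$ corresponds to a finite free module $D_n$ over $(W/p^n)((t))$, with a Frobenius $\varphi$ lying over $t\mapsto t^p$ and a connection. Write $\theta$ for the action of $t\,d/dt$. The \emph{Cartier operator} $\psi$ is the left inverse of $\varphi$ that kills $t^j\varphi(D_n)$ for $0<j<p$.

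A \emph{Cartier lattice} is a finitely generated $S$-submodule $Y\subset D_n$ that is stable under $\psi$ and $\theta$ and satisfies $Y[1/t]=D_n$. There is a smallest one (Lemma \ref{lem: minimal lattice}). Let $\mu_n(T)$ be its minimal number of generators. This integer is computed from the finite Galois module $T/p^nT$ and the parameter $t$.

\begin{theorem}\label{thm: local}
The representation $V$ is geometric if and only if there is a finite separable extension $F'/F$ for which the sequence $\mu_n(T|_{G_{F'}})$ is bounded. If $\mu_n(T)\leq r$ for all $n$, then $V$ is the unit-root part of an overconvergent $F$-isocrystal of rank at most $r$.
\end{theorem}

\subsubsection{Global results}
Let $d=\dim X$. After shrinking $X$, choose invertible \'etale coordinates $t_1,\dots,t_d$ and put $\theta_i=t_i\,\partial/\partial t_i$. Let $\Ed$ be the field of overconvergent functions defined on some dense open subset of $X$ (see \S\ref{sec: rings}).

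For a lisse $\Q_p$-sheaf $V$, let $D_V$ be the space of sections, over varying dense open subsets, of the unit-root $F$-isocrystal attached to the dual of $V$. We identify $D_V$ with $D_V\otimes\Omega^d$ by means of $d\log t_1\wedge\dots\wedge d\log t_d$. It carries a Cartier operator $\psi$, as above.

\begin{definition}\label{def: log form}
A \emph{logarithmic form} of $V$ is an element of a finitely generated $W$-submodule of $D_V$ on which $\psi$ is bijective. We let $H(V)\subset D_V$ be the $\Ed$-span of the logarithmic forms and all their derivatives.
\end{definition}

Every nonzero $V$ has nonzero logarithmic forms. They are obtained by lifting forms $d\log u_1\wedge\dots\wedge d\log u_d$ from the first layer of the tower cut out by $V$. When $k$ is algebraically closed, they are the $W[1/p]$-linear combinations of the solutions of $\psi(f)=f$.

\begin{theorem}\label{thm: global}
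Let $V$ be a lisse $\Q_p$-sheaf on $X$.
\begin{enumerate}
\item The sheaf $V$ is geometric if and only if $H(V)$ is finite dimensional over $\Ed$.
\item In that case $H(V)$ is stable under Frobenius. Its dual $M(V)$ is an overconvergent $F$-isocrystal on a dense open subset, with nonnegative slopes and unit-root part $V$. It is a subquotient of every $M$ with these properties. In particular, $M\cong M(V)$ if $M$ is irreducible and $V\neq0$.
\item Suppose that $V$ is irreducible, and let $f$ be any nonzero logarithmic form. Then $V$ is geometric if and only if, for each $i$, there is an equation
\[ \theta_i^rf+a_{r-1}\theta_i^{r-1}f+\dots+a_0f=0,\qquad a_0,\dots,a_{r-1}\in\Ed. \]
If $d=1$ and $\psi(f)=f$, the least order of such an equation is the rank of $M(V)$.
\end{enumerate}
\end{theorem}

No Frobenius structure and no convergence condition is imposed on the equations in part 3. Both are consequences.

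Kramer-Miller uses the word geometric for all the graded pieces of the slope filtration. This wider class can be recognized as well.

\begin{corollary}\label{cor: all pieces}
A sheaf $V$ is a subquotient of the slope zero graded piece of an overconvergent $F$-isocrystal on a dense open subset if and only if there is a sheaf $\chi$ of rank one, on a dense open subset, such that $H(\chi)$ and $H(V\otimes\chi)$ are finite dimensional.
\end{corollary}

Tsuzuki suggested that geometric sheaves might be characterized by the growth of their ramification. Our last result rules this out. It also shows that Theorem \ref{thm: global} cannot be reduced to Theorem \ref{thm: local}.

\begin{theorem}\label{thm: no local-global}
Let $k$ be finite. Let $\rho$ be a geometric sheaf of rank one on an open subset $U\subset\mathbb{P}^1_k$, with infinite monodromy at a rational point. Then there are uncountably many sheaves $\rho'$ of rank one on $U$ such that:
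\begin{enumerate}
\item at every closed point of $\mathbb{P}^1_k$, the local representation of $\rho'$ is geometric and has the same ramification breaks as that of $\rho$;
\item the sheaf $\rho'$ is not geometric.
\end{enumerate}
\end{theorem}

\subsection{The Cartier operator and earlier work}
The proof of Theorem \ref{thm: global} has two halves. First, $\psi$ divides pole orders by $p$. So when $V=M^{unit}$, the logarithmic forms lift to overconvergent sections of $M^\vee$, and $H(V)$ has finite dimension. Second, we show that $\psi$ preserves the dimension of every finite dimensional differential $\Ed$-submodule of $D_V$. Since $H(V)\subset\psi(H(V))$, finite dimensionality forces equality, and this produces the Frobenius structure.

Several of the tools are adapted from earlier work. The contraction property of $\psi$ goes back to Dwork and Monsky \cite{Mo}. For \'etale $(\varphi,\Gamma)$-modules, Cherbonnier and Colmez \cite{CC} proved that $\psi$-invariant vectors are overconvergent. Our logarithmic vectors and minimal Cartier lattices are modeled on Colmez's modules $D^\sharp$ and $D^\natural$ \cite{Co}; see also Blickle's minimal $\gamma$-sheaves \cite{Bl}. Lemma \ref{lem: integral} is a variant of the factorization theorems of Dwork and Robba \cite{DR}, and Proposition \ref{prop: descent} is related to the Frobenius antecedents of Christol and Dwork \cite{CD}.

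The idea of studying an overconvergent $F$-isocrystal inside its top slope quotient is due to de Jong \cite{dJ}, and it is central in \cite{Ts} and \cite{DA}. Versions of the slope assertion in Proposition \ref{prop: embedded} appear in those papers. We prove it by another method, and we do not use the minimal slope theorem. What is new here is the construction of $H(V)$ from $V$ alone, together with the criteria that result from it.

\subsection{The question of motivic origin}
Our criteria detect the existence of an overconvergent $F$-isocrystal. They do not produce a family of varieties. On a curve over a finite field, an irreducible overconvergent $F$-isocrystal is automorphic up to a twist \cite{Abe}, so there the word geometric is well justified. We prove nothing about motivic origin in higher dimension or over $k((t))$. The criteria also involve all the layers of the tower of $V$, so they are not a decision procedure.

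\subsection{Outline}
Section \ref{sec: rings} introduces the rings and proves the basic estimate, and \S\ref{sec: cartier} defines the Cartier operator. Logarithmic forms are studied in \S\ref{sec: log}. Section \ref{sec: ode} treats differential equations satisfied inside a unit-root $F$-isocrystal, and \S\ref{sec: lattices} treats Cartier lattices. The theorems are proved in \S\ref{sec: main}.

\section{Conventions}
We treat two cases together. In the \emph{global case}, $F$ is the function field of $X$. In the \emph{local case}, $F=k((t))$, $d=1$ and $t_1=t$. We put $R=W$ in the global case and $R=S$ in the local case. The letter $U$ denotes a nonempty principal open subset of $X$. In the local case it should be ignored.

Let $J=\{0,\dots,p-1\}^d$. We use the multi-index notation $t^j$ and $\theta^a$. Representations are continuous, and \emph{slopes} are generic slopes, normalized by $v_p(p)=1$. All $F$-isocrystals are taken with respect to the $p$-power Frobenius. A sheaf with coefficients in a finite extension of $\Q_p$ is regarded as a $\Q_p$-sheaf.

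\section{Some rings}\label{sec: rings}

\subsection{Convergent and overconvergent functions}
In the global case we may assume that $X$ is affine and \'etale over $\mathbb{G}_m^d$. Lift it to an \'etale algebra over $W[t_1^{\pm1},\dots,t_d^{\pm1}]$. Localizing gives a lift $A=A_U$ of each $U$. Let $\widehat A$ be its $p$-adic completion and let $A^\dagger\subset\widehat A$ be its weak completion. Set
\[ \OO=\varinjlim_U\widehat A_U,\qquad \Od=\varinjlim_U A_U^\dagger . \]
In the local case let $A=S[1/t]$. Let $\OO=\widehat A$ be the integral Amice ring, and let $\Od=A^\dagger$ be its subring of overconvergent series.

In both cases $\Od\subset\OO$ are discrete valuation rings with uniformizer $p$ and residue field $F$. Their fraction fields are $\Ed\subset\E$. Let $\sigma$ be the lift of Frobenius with $\sigma(t_i)=t_i^p$. It preserves $A^\dagger$, as do the derivations $\theta_i$, and
\begin{equation}\label{eq: free}
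A^\dagger=\bigoplus_{j\in J}t^j\sigma(A^\dagger),\qquad \widehat A=\bigoplus_{j\in J}t^j\sigma(\widehat A).
\end{equation}
See \cite{vdP} for these facts in the global case.

\subsection{The filtration by pole order}
Fix $U$ and generators $z_1,\dots,z_s$ of the $R$-algebra $A$. In the local case take the single generator $1/t$. For a real number $m$, let $A_m$ be the $R$-span of the monomials in the $z_\nu$ of degree at most $m$. It is zero when $m<0$. For $c\geq0$ define
\[ P_{c,m}=\Big\{\sum_{i\geq0}p^ia_i\ \Big|\ a_i\in A_{m+ci}\Big\}\subset\widehat A . \]
These modules increase with $c$ and $m$. We have $P_{0,0}=R$ and
\begin{equation}\label{eq: filtration}
P_{c,m}P_{c,m'}\subset P_{c,m+m'},\qquad pP_{c,m}\subset P_{c,m-c},\qquad A^\dagger=\bigcup_cP_{c,c}.
\end{equation}
If $w\geq0$ and $\theta_i(z_\nu)\in P_{c,w}$ for all $\nu$, then $\theta_i(P_{c,m})\subset P_{c,m+w}$.

The following standard fact replaces compactness when $k$ is infinite.

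\begin{lemma}\label{lem: compact}
Let $(E_n)$ be an inverse system of finitely generated $R$-modules. Let $C_n\subset E_n$ be nonempty cosets of submodules, with $C_{n+1}$ mapping into $C_n$. Then $\varprojlim C_n$ is nonempty.
\end{lemma}
\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $R$. The images of the $C_n$ in $E_n/\mathfrak m^nE_n$ are cosets in modules of finite length. They satisfy the Mittag-Leffler condition, so their limit is nonempty. A point of this limit gives a point of $\varprojlim C_n$, because $E_n$ is $\mathfrak m$-adically complete and $C_n$ is closed.
\end{proof}

\begin{lemma}\label{lem: closed}
For $y_1,\dots,y_h\in\widehat A^{\,r}$, the module $\sum_lP_{c,m_l}\,y_l$ is $p$-adically closed in $\widehat A^{\,r}$.
\end{lemma}
\begin{proof}
Let $y$ lie in the closure. Let $E_n=\prod_l\prod_{i<n}A_{m_l+ci}$, and let $C_n$ consist of the $(a_{l,i})\in E_n$ with $\sum p^ia_{l,i}y_l\equiv y \bmod p^n$. Apply Lemma \ref{lem: compact}.
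\end{proof}

\begin{lemma}\label{lem: contraction}
Let $\psi:\widehat A^{\,r}\to\widehat A^{\,r}$ be additive, with $\psi(\sigma(a)y)=a\psi(y)$ for $a\in\widehat A$. If $\psi$ preserves $(A^\dagger)^r$, then there is $c$ such that
\[ \psi(P_{c,m}^{\,r})\subset P_{c,\,m/p+c}^{\,r}\qquad\text{for all }m\geq0. \]
Without that assumption the inclusion holds modulo $p^n$, with $c$ depending on $n$.
\end{lemma}
\begin{proof}
We claim that there is a finite set $B\subset A$ such that, for all large $c$ and all $m\geq0$,
\begin{equation}\label{eq: division}
P_{c,m}\subset\sum_{b\in B}b\,\sigma(P_{c,m/p}).
\end{equation}
In the local case take $B=\{t^j:|j|<p\}$. In the global case let $B$ consist of the monomials in the $z_\nu$ with all exponents less than $p$. Take $c$ so large that $\sigma(z_\nu)-z_\nu^p\in pP_{c,c}$ for all $\nu$. By \eqref{eq: filtration}, $\sigma(z^a)-z^{pa}$ lies in $pP_{c,\,p|a|+c}$ for every multi-index $a$. Since $\sigma$ is bijective on $W$, this gives
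\[ P_{c,m}\subset\sum_{b\in B}b\,\sigma(A_{m/p})+pP_{c,m+c}. \]
Iterating proves \eqref{eq: division}.

Let $e_l$ be the standard basis. Choose $c$ so that the finitely many vectors $\psi(be_l)$ lie in $P_{c,c}^{\,r}$, or do so modulo $p^n$. The lemma follows from \eqref{eq: filtration} and \eqref{eq: division}.
\end{proof}

\section{$F$-isocrystals and the Cartier operator}\label{sec: cartier}

\subsection{$(\varphi,\nabla)$-modules}
A \emph{$(\varphi,\nabla)$-module} over $\E$ or $\Ed$ is a finite dimensional vector space with the following structure. It has a $\sigma$-semilinear map $\varphi$ whose linearization is bijective. It also has commuting operators $\theta_1,\dots,\theta_d$ that satisfy the Leibniz rule and $\theta_i\varphi=p\varphi\theta_i$. We use four standard facts.
\begin{enumerate}[label=(\roman*)]
\item The $(\varphi,\nabla)$-modules over $\Ed$ (resp.\ $\E$) are the overconvergent (resp.\ convergent) $F$-isocrystals on sufficiently small $U$ \cite[\S2.5]{Be}. In the local case this is the definition, and the category does not depend on the lift of Frobenius \cite[\S3.4]{Ts98}.
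\item A $(\varphi,\nabla)$-module over $\E$ has a slope filtration. The piece of smallest slope is a subobject, and the piece of largest slope is a quotient \cite{Ka79}.
\item The unit-root $(\varphi,\nabla)$-modules over $\E$ correspond to the lisse $\Q_p$-sheaves on sufficiently small $U$, or to the representations of $G_F$ in the local case \cite{Ka73,Cr}.
\item If all slopes are $\geq0$, the matrices of the iterates $\varphi^n$ in a fixed basis are bounded. If all slopes are $>0$, they tend to zero. This follows from the Dieudonn\'e--Manin classification.
\end{enumerate}

Let $D_V$ be the unit-root module attached to the dual of $V$. Dualizing Definition \ref{def: geometric}, we see that $V$ is geometric if and only if there is a $(\varphi,\nabla)$-module $N$ over $\Ed$, with slopes $\leq0$, such that $D_V$ is the slope zero quotient of $N\otimes\E$.

\subsection{The Cartier operator}
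Let $N$ be a $(\varphi,\nabla)$-module over $\E$ or $\Ed$. By \eqref{eq: free},
\begin{equation}\label{eq: decomposition}
N=\bigoplus_{j\in J}t^j\varphi(N).
\end{equation}
Define $\psi\big(\sum_jt^j\varphi(f_j)\big)=f_0$. This operator commutes with morphisms and satisfies
\begin{equation}\label{eq: psi}
\psi\varphi=1,\qquad \psi(\sigma(a)f)=a\psi(f),\qquad \psi\theta_i=p\theta_i\psi,\qquad f=\sum_{j\in J}t^j\varphi\psi(t^{-j}f).
\end{equation}
We call an $\OO$-lattice \emph{stable} if it is preserved by $\psi$ and by every $\theta_i$.

\begin{lemma}\label{lem: stable lattice}
Let $N$ be a $(\varphi,\nabla)$-module over $\E$. If its slopes are $\leq0$, it has a stable lattice. If its slopes are $<0$, then $\psi^n$ tends to zero uniformly on every lattice.
\end{lemma}
\begin{proof}
Let $L$ be any lattice. For $f\in N$ and $g\in N^\vee$ we have $\langle\psi^nf,g\rangle=\psi^n\langle f,\varphi^ng\rangle$. Apply fact (iv) to $N^\vee$. It shows that the $\OO$-modules $\psi^n(L)$ lie in one lattice, and that they tend to zero when the slopes of $N$ are negative.

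If $e$ is a basis of $N$, the lattice spanned by $\varphi^n(e)$ is preserved by the $\theta_i$ for large $n$. So the operators $\theta^a$ are uniformly bounded as well. Hence $\sum_{a,n}\theta^a\psi^n(L)$ is a lattice, and it is stable by \eqref{eq: psi}.
\end{proof}

Choose a basis of a stable lattice. When $U$ is small enough, the $\widehat A$-span of this basis is preserved by $\psi$ and the $\theta_i$. We call such a span a \emph{model} of $N$.

\section{Logarithmic vectors}\label{sec: log}

\subsection{Towers}
Let $N$ be a $(\varphi,\nabla)$-module over $\E$. A subset of $N$ is \emph{bounded} if its coordinates in some basis lie in $p^{-e}\widehat A_U$ for some $e$ and $U$, and if modulo each power of $p$ they lie in a finitely generated $R$-module. This does not depend on the basis, and it is preserved by linear maps. A \emph{tower} is a bounded sequence $f_0,f_1,\dots$ with $\psi(f_{i+1})=f_i$. We use the same words in $L/pL$ when $L$ is a model.

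\begin{definition}
Let $\Lambda(N)$ be the set of initial terms $f_0$ of towers in $N$.
\end{definition}

This is an $R[1/p]$-module, it is functorial in $N$, and $\psi(\Lambda(N))=\Lambda(N)$.

\begin{lemma}\label{lem: lifting}
Let $L$ be a model, and let $Q$ be either $L/pL$ or a model of another $(\varphi,\nabla)$-module. Let $\pi:L\to Q$ be an $\widehat A$-linear surjection commuting with $\psi$. For every tower $(g_i)$ in $Q$ there is a tower $(f_i)$ in $L$ with $\pi(f_0)=g_0$.
\end{lemma}
\begin{proof}
Choose lifts $h_i\in L$ of the $g_i$ that form a bounded set. Let $E_n\subset L/p^nL$ be their $R$-span, and put $E_n'=\sum_{l\geq0}\psi^l(E_n)$. By Lemma \ref{lem: contraction}, the image of $P_{c,m}^{\,r}$ in $L/p^nL$ is $\psi$-stable for a suitable $c$ and all $m\geq2c$. Hence $E_n'$ is finitely generated.

Let $R$ act on the $i$-th factor of $\prod_{i=0}^nE_n'$ through $\sigma^i$. This module is finitely generated, since $\sigma:R\to R$ is finite. Let $C_n$ be the set of its elements $(f_0,\dots,f_n)$ that satisfy $\psi(f_{i+1})=f_i$ and $\pi(f_0)\equiv g_0\bmod p^n$. It is a coset of a submodule, and it contains $(\psi^nh_n,\dots,\psi h_n,h_n)$. By Lemma \ref{lem: compact} the limit of the $C_n$ is nonempty. A point of this limit is the desired tower.
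\end{proof}

\subsection{Existence and overconvergence}

\begin{proposition}\label{prop: Lambda}
Let $N$ be a $(\varphi,\nabla)$-module over $\E$ with slopes $\leq0$.
\begin{enumerate}[label=(\alph*)]
\item If the slopes are $<0$, then $\Lambda(N)=0$.
\item If $N\to N'$ is surjective, then so is $\Lambda(N)\to\Lambda(N')$.
\item If $N$ is unit-root, then $\Lambda(N)$ spans $N$ over $\E$.
\item If $N=N^\dagger\otimes\E$ for a $(\varphi,\nabla)$-module $N^\dagger$ over $\Ed$, then $\Lambda(N)\subset N^\dagger$.
\item In the global case, $\Lambda(N)$ is the union of the finitely generated $W$-submodules of $N$ on which $\psi$ is bijective.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) A tower lies in one lattice, and $f_0=\psi^i(f_i)$. Apply Lemma \ref{lem: stable lattice}.

(b) The image of a stable lattice of $N$ is a stable lattice of $N'$. After scaling and shrinking $U$, we obtain a surjection of models whose target contains a given tower. Apply Lemma \ref{lem: lifting}.

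(c) Let $L$ be the model given by a lattice $T$ in the representation attached to $N$. An element of $L/pL$ fixed by $\psi$ is a constant tower, so it lifts to $\Lambda(N)$ by Lemma \ref{lem: lifting}. We may shrink $U$. By Nakayama's lemma it therefore suffices to show that the $\psi$-fixed vectors span $L\otimes F$ over $F$.

Let $F'/F$ be a finite Galois extension trivializing $T/pT$. Then $L\otimes F$ is the space of Galois invariants of $(T/pT)\otimes F'$. The $t_i$ form a $p$-basis of $F'$, so $\psi$ is defined on $F'$. The trace map from $(T/pT)\otimes F'$ to $L\otimes F$ is $F$-linear and surjective, and it commutes with $\psi$. So it is enough to show that the $\psi$-fixed elements of $F'$ span $F'$ over $F$.

Write $F'=F(y)$. Replacing $y$ by $y+t_1$ if necessary, assume that $\theta_1y\neq0$. For $a\in F^p$ with $a\neq y$, the element $\theta_1y/(y-a)$ represents the form
\[ d\log(y-a)\wedge d\log t_2\wedge\dots\wedge d\log t_d . \]
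Under this identification $\psi$ is the classical Cartier operator, so the element is fixed. Take $[F':F]$ distinct values of $a$. The resulting elements are linearly independent over $F$, since a relation would give a nonzero polynomial of degree less than $[F':F]$ vanishing at $y$.

(d) Since $N^\dagger$ is $p$-adically dense in $N$, a stable lattice has a basis in $N^\dagger$. In this basis $\psi$ preserves $(A^\dagger)^r$ when $U$ is small. After scaling, a given tower $(f_i)$ lies in $\widehat A^{\,r}$. Take $c>0$ as in Lemma \ref{lem: contraction}. For each $n$ there is $m$ such that every $f_i$ lies in $A_m^r+p^n\widehat A^{\,r}$. For large $i$ we get
\[ f_0=\psi^i(f_i)\in P^{\,r}_{c,\,m/p^i+2c}+p^n\widehat A^{\,r}\subset P^{\,r}_{c,3c}+p^n\widehat A^{\,r}. \]
By Lemma \ref{lem: closed}, $f_0$ lies in $P^{\,r}_{c,3c}\subset(A^\dagger)^r$.

(e) Such a submodule clearly lies in $\Lambda(N)$. Conversely, let $L$ be a model and let $\Lambda_L$ be the set of initial terms of towers in $L$. By Lemma \ref{lem: contraction}, all towers in $L/pL$ lie in one finite dimensional $\psi$-stable space $E$. They then lie in $\bigcap_l\psi^l(E)$, on which $\psi$ is bijective. So if a tower in $L$ has $f_0\in pL$, then all of its terms lie in $pL$. This shows that $\Lambda_L/p\Lambda_L$ injects into $E$. As $\Lambda_L$ is $p$-adically separated and torsion free, it is a finite free $W$-module. The map $\psi$ is surjective on it, hence bijective.
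\end{proof}

By part (e), the logarithmic forms of Definition \ref{def: log form} are the elements of $\Lambda(D_V)$. In the local case too, we define $H(V)$ to be the $\Ed$-span of the vectors $\theta^af$ with $f\in\Lambda(D_V)$.

\subsection{Overconvergent submodules of a unit-root module}
Let $H\subset D_V$ be a finite dimensional $\Ed$-subspace stable under $\varphi$ and the $\theta_i$. By \eqref{eq: decomposition} the linearization of $\varphi$ on $H$ is injective, so $H$ is a $(\varphi,\nabla)$-module over $\Ed$. Its rank may be larger than the rank of $V$.

\begin{proposition}\label{prop: embedded}
Suppose that $H$ spans $D_V$ over $\E$. Then the slopes of $H$ are $\leq0$, and $D_V$ is the slope zero quotient of $H\otimes\E$. Moreover $H(V)\subset H$.
\end{proposition}
\begin{proof}
We may assume that $V\neq0$. Let $\lambda$ be the largest slope of $H$. Then $\lambda\geq0$, because $D_V$ is a quotient of $H\otimes\E$. Let $E$ be a nonzero isocrystal over $k$ of pure slope $-\lambda$. The module $H\otimes E\otimes\E$ has slopes $\leq0$ and a nonzero unit-root quotient. By parts (b), (c) and (d) of Proposition \ref{prop: Lambda}, $\Lambda(H\otimes E\otimes\E)$ is nonzero and lies in $H\otimes E$. Since $H\otimes E$ injects into $D_V\otimes E$, we get $\Lambda(D_V\otimes E)\neq0$. Part (a) now gives $\lambda=0$.

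Let $D'$ be the slope zero quotient of $H\otimes\E$, and let $D''$ be the kernel of $D'\to D_V$. By (b) and (d), any $f\in\Lambda(D'')$ lifts to an element of $H$. This element maps to zero in $D_V$, so it is zero. Thus $\Lambda(D'')=0$, and $D''=0$ by (c). Finally, (b) and (d) give $\Lambda(D_V)\subset H$, and hence $H(V)\subset H$.
\end{proof}

\section{Differential equations in a unit-root $F$-isocrystal}\label{sec: ode}
An arbitrary connection over $\Ed$ need not have a Frobenius antecedent. In this section we show that a connection contained in $D_V$ always has one, and that it is given by $\psi$.

\subsection{Integrality}

\begin{lemma}\label{lem: integral}
Let $\theta$ be one of the $\theta_i$, and let $f\in D_V$ be nonzero. Suppose that $f$ is killed by a nonzero polynomial in $\theta$ with coefficients in $\Ed$. Then the monic polynomial of least order that kills $f$ has coefficients in $\Od$.
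\end{lemma}
\begin{proof}
Let $r$ be the least order and put $y_l=\theta^lf$. Scale the operator so that its coefficients lie in $\Od$ and one of them is a unit. Let $s$ be the largest index of a unit coefficient. We must show that $s=r$, so suppose that $s<r$. Then
\[ y_s=\sum_{0\leq l\leq r,\ l\neq s}b_ly_l, \]
where $b_l\in\Od$, and $p$ divides $b_l$ for $l>s$. After scaling $f$ and shrinking $U$, all the $y_l$ lie in a model $L$ and all the $b_l$ lie in $A^\dagger$.

Choose $w>0$ such that $P_{w,w}$ contains the $\theta(z_\nu)$, the $b_l$ for $l<s$, and the $b_l/p$ for $l>s$. Put $c=(r+1)w$. By \eqref{eq: filtration} we have $b_l\in P_{c,(s-l)w}$ for all $l$. Applying $\theta$ repeatedly, we obtain for each $m\geq s$ a finite relation
\begin{equation}\label{eq: derived}
y_m=\sum_{l\geq0}b_{m,l}\,y_l,\qquad b_{m,l}\in P_{c,(m-l)w},\qquad p\mid b_{m,l}\ \text{ for } l\geq m.
\end{equation}
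Indeed, both conditions pass from $m$ to $m+1$ under the recursion $b_{m+1,l}=\theta(b_{m,l})+b_{m,l-1}$.

Let $Q_m=\sum_{l<s}P_{c,(m-l)w}\,y_l$, so that $b_{m,l}Q_l\subset Q_m$. We claim that $y_m\in Q_m+p^nL$ for all $m,n\geq0$. This is clear if $n=0$ or $m<s$. For the other cases use induction on $n$, and for fixed $n$ use induction on $m$. In \eqref{eq: derived}, the terms with $l<m$ lie in $Q_m+p^nL$ by the claim for $(l,n)$. The terms with $l\geq m$ lie there by the claim for $(l,n-1)$, since $p$ divides $b_{m,l}$. This proves the claim.

By Lemma \ref{lem: closed} we get $y_s\in Q_s$. This is a monic equation for $f$ of order $s<r$ over $\Ed$, which is a contradiction.
\end{proof}

\subsection{Frobenius descent}

\begin{proposition}\label{prop: descent}
Let $H\subset D_V$ be a finite dimensional $\Ed$-subspace stable under the $\theta_i$. Then $\psi(H)$ is such a subspace as well. It has the same dimension as $H$, and $\varphi(\psi(H))\subset H$.
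\end{proposition}
\begin{proof}
By \eqref{eq: psi}, $H'=\psi(H)$ is an $\Ed$-subspace stable under the $\theta_i$. It is spanned by the $\psi(t^jh)$, where $j\in J$ and $h$ runs over a basis of $H$. So it is finite dimensional.

By Lemma \ref{lem: integral}, each vector of $H'$ satisfies a monic equation over $\Od$ in each $\theta_i$. By induction on the total order, its derivatives span a finitely generated $\Od$-module. Hence $H'$ has an $\Od$-lattice preserved by the $\theta_i$. Write a basis of this lattice as a column $e$, so that $\theta_ie=G_ie$ with $G_i$ a matrix over $\Od$.

By \eqref{eq: decomposition}, the entries of $\varphi(e)$ are linearly independent over $\Ed$. By the last formula in \eqref{eq: psi}, their span contains $H$. We have
\[ \theta_i\varphi(e)=p\,\sigma(G_i)\varphi(e). \]
Since $\Od$ is a discrete valuation ring, we may reorder $e$ so that the entries of $\begin{pmatrix}1&\Xi\end{pmatrix}\varphi(e)$ form a basis of $H$, for some matrix $\Xi$ over $\Od$. Write $\sigma(G_i)=\left(\begin{smallmatrix}\alpha_i&\beta_i\\ \gamma_i&\delta_i\end{smallmatrix}\right)$ in the corresponding blocks. The stability of $H$ under $\theta_i$ says that
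\begin{equation}\label{eq: riccati}
\theta_i\Xi=p\,(\alpha_i\Xi+\Xi\gamma_i\Xi-\beta_i-\Xi\delta_i).
\end{equation}

Write $\Xi=\sum_{j\in J}t^j\sigma(\Xi_j)$. Suppose that $\Xi_j\neq0$ for some $j\neq0$, and choose such a $j$ with $v=v_p(\Xi_j)$ minimal. Then $\Xi\equiv\sigma(\Xi_0)\bmod p^v$. So modulo $p^{v+1}$, the right side of \eqref{eq: riccati} has entries in $\sigma(\Od)$. Comparing the components of $t^j$ gives
\[ (j_i+p\theta_i)\,\Xi_j\equiv0\mod p^{v+1}\qquad\text{for all }i. \]
This is impossible, because some $j_i$ is a unit.

Thus $\Xi=\sigma(\Xi_0)$. Let $H_0$ be the span of the entries of $\begin{pmatrix}1&\Xi_0\end{pmatrix}e$. Then $H$ is the $\Ed$-span of $\varphi(H_0)$, and so $\psi(H)=H_0$. Both assertions follow.
\end{proof}

\begin{corollary}\label{cor: frobenius}
Let $\Sigma\subset D_V$ be a subset with $\Sigma\subset\psi(\Sigma)$. Let $H$ be the $\Ed$-span of all the derivatives of the elements of $\Sigma$. If $H$ is finite dimensional, then it is stable under $\varphi$.
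\end{corollary}
\begin{proof}
The space $\psi(H)$ contains $\Sigma$ and is stable under the $\theta_i$, so it contains $H$. The dimensions agree, so $\psi(H)=H$. Hence $\varphi(H)\subset H$.
\end{proof}

\section{Cartier lattices}\label{sec: lattices}
This section concerns the local case. Let $L\subset D_V$ be the $\OO$-lattice attached to the dual of $T$, so that $D_n=L/p^nL$.

\begin{lemma}\label{lem: minimal lattice}
Each $D_n$ has a smallest Cartier lattice $Y_n$, and $Y_{n+1}$ maps onto $Y_n$.
\end{lemma}
\begin{proof}
Let $e$ be a basis of $D_n$, and let $Y$ be the $S$-span of the basis $\varphi^n(e)$. It is stable under $\theta$, because $\theta\varphi^n=p^n\varphi^n\theta$. Choose $a\geq0$ such that $t^{-a}Y$ contains $\psi(Y)$ and $\varphi(Y)$. Then $\psi(t^{-pa}Y)\subset t^{-2a}Y$, so $t^{-pa}Y$ is a Cartier lattice.

We have $\varphi^l(t^{a+1}Y)\subset t^{a+1+l}Y$ for all $l$. Any Cartier lattice contains the right side for large $l$. Applying $\psi^l$, we see that it contains $t^{a+1}Y$. So the intersection $Y_n$ of all Cartier lattices is a Cartier lattice.

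The image of $Y_{n+1}$ in $D_n$ is a Cartier lattice, so it contains $Y_n$. The elements of $Y_{n+1}$ that map into $Y_n$ form a Cartier lattice, so they exhaust $Y_{n+1}$.
\end{proof}

Put $Y_\infty=\varprojlim Y_n\subset L$. It is stable under $\psi$ and $\theta$, and it maps onto each $Y_n$. In particular it spans $D_V$ over $\E$.

\begin{lemma}\label{lem: generators}
The sequence $\mu_n(T)$ is bounded by $r$ if and only if $Y_\infty$ is generated over $S$ by $r$ elements.
\end{lemma}
\begin{proof}
One direction is clear. Suppose that $\mu_n(T)\leq r$ for all $n$. The surjections $Y_{n+1}\otimes_Sk\to Y_n\otimes_Sk$ are then bijective for large $n$. By Nakayama's lemma there are $r$ elements of $Y_\infty$ that generate every $Y_n$. Their $S$-span is $p$-adically closed in $L$ by Lemma \ref{lem: closed}, so it equals $Y_\infty$.
\end{proof}

Call a $(\varphi,\nabla)$-module over $\Ed$ \emph{regular} if it has a basis in which the matrix of $\varphi$ lies in $GL_r(S[1/p])$ and the matrix of $\theta$ has entries in $S[1/p]$. The next lemma is due to Kedlaya. We recall how it follows from \cite{Ke}.

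\begin{lemma}\label{lem: regular}
Every $(\varphi,\nabla)$-module $N$ over $\Ed$ becomes regular after a finite separable extension of $F$.
\end{lemma}
\begin{proof}
Let $\mathcal R$ be the Robba ring, and let $\mathcal R^+\subset\mathcal R$ be the ring of analytic functions on the open unit disc. By the $p$-adic local monodromy theorem \cite[Theorem 1.1]{Ke}, the connection on $N\otimes\mathcal R$ is unipotent after a finite separable extension. Make this extension, and again write $t$ for a parameter and $\sigma$ for the lift $t\mapsto t^p$. Then $N\otimes\mathcal R=N_0\otimes\mathcal R$, where $N_0$ is the space of vectors killed by a power of $\theta$. The map $\varphi$ is bijective on $N_0$.

Every matrix in $GL_r(\mathcal R)$ is the product of a matrix in $GL_r(\Ed)$ and a matrix in $GL_r(\mathcal R^+)$ \cite[\S6]{Ke}. So some basis of $N$ is also a basis of $N_0\otimes\mathcal R^+$. It has the required property, because $\Ed\cap\mathcal R^+=S[1/p]$.
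\end{proof}

\begin{proposition}\label{prop: finite generation}
Let $N$ be regular with slopes $\leq0$, and let $\pi:N\otimes\E\to D_V$ be a surjective morphism. Then $Y_\infty$ is finitely generated over $S$.
\end{proposition}
\begin{proof}
Let $N^+$ be the $S[1/p]$-span of a basis as in the definition of regularity. Then $N^+=\bigoplus_jt^j\varphi(N^+)$, so $N^+$ is stable under $\psi$ as well as $\theta$.

By Lemma \ref{lem: stable lattice}, $N\otimes\E$ has a stable lattice. Scale it so that its image contains $L$, and intersect it with $\pi^{-1}(L)$. This gives a stable lattice $L'$ with $\pi(L')=L$. The $S$-module $Y'=N^+\cap L'$ is finitely generated, because $S[1/p]\cap\OO=S$. It is stable under $\psi$ and $\theta$, and $Y'[1/t]$ is $p$-adically dense in $L'$.

It follows that the image of $\pi(Y')$ in $D_n$ is a Cartier lattice, and so contains $Y_n$. By Lemma \ref{lem: closed} we get $Y_\infty\subset\pi(Y')$. The proposition follows, since $S$ is Noetherian.
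\end{proof}

\section{Main results}\label{sec: main}

\subsection{The general criterion}

\begin{theorem}\label{thm: criterion}
Parts 1 and 2 of Theorem \ref{thm: global} hold, in both the local and the global case.
\end{theorem}
\begin{proof}
Suppose that $V$ corresponds to $M^{unit}$. Let $H$ be the image of $M^\vee$ under the surjection $M^\vee\otimes\E\to D_V$. It is finite dimensional over $\Ed$ and stable under the $\theta_i$. By parts (b) and (d) of Proposition \ref{prop: Lambda}, it contains $\Lambda(D_V)$. Hence $H(V)\subset H$, and $H(V)$ is finite dimensional.

Conversely, suppose that $H(V)$ is finite dimensional. By Corollary \ref{cor: frobenius}, applied to $\Sigma=\Lambda(D_V)$, it is stable under $\varphi$. It spans $D_V$ by Proposition \ref{prop: Lambda}(c). By Proposition \ref{prop: embedded}, its dual $M(V)$ has nonnegative slopes and unit-root part $V$. So $V$ is geometric.

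For any $M$ as in the first paragraph, $H(V)$ is a subobject of the quotient $H$ of $M^\vee$. So $M(V)$ is a subquotient of $M$.
\end{proof}

\begin{corollary}\label{cor: subquotients}
Subquotients of geometric sheaves are geometric.
\end{corollary}
\begin{proof}
If $V''$ is a quotient of $V$, then $H(V'')\subset H(V)$. If $V'\subset V$, then $H(V)$ surjects onto $H(V')$ by Proposition \ref{prop: Lambda}(b).
\end{proof}

\subsection{Local results}

\begin{proof}[Proof of Theorem \ref{thm: local}]
Suppose that $\mu_n(T)\leq r$ for all $n$. By Lemma \ref{lem: generators}, the $\Ed$-span $H$ of $Y_\infty$ has dimension at most $r$. It is stable under $\theta$. It is also stable under $\psi$, because
\[ \psi\Big(\sum_jt^j\sigma(a_j)\,y\Big)=\sum_ja_j\,\psi(t^jy)\qquad\text{for } a_j\in\Ed,\ y\in Y_\infty . \]
By Proposition \ref{prop: descent} we get $\psi(H)=H$ and $\varphi(H)\subset H$. By Proposition \ref{prop: embedded}, $V$ is the unit-root part of $H^\vee$.

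Now suppose that $\mu_n(T|_{G_{F'}})$ is bounded. Then $V|_{G_{F'}}$ is the unit-root part of an overconvergent $F$-isocrystal over $F'$. The pushforward of this $F$-isocrystal to $F$ is overconvergent, and its unit-root part is $\mathrm{Ind}_{G_{F'}}^{G_F}(V|_{G_{F'}})$. This representation contains $V$. So $V$ is geometric by Corollary \ref{cor: subquotients}.

Conversely, let $V$ correspond to $M^{unit}$. By Lemma \ref{lem: regular}, $M^\vee$ is regular over some $F'$. Proposition \ref{prop: finite generation} and Lemma \ref{lem: generators} show that $\mu_n(T|_{G_{F'}})$ is bounded.
\end{proof}

\subsection{Global results}

\begin{proof}[Proof of Theorem \ref{thm: global}]
Only part 3 remains. If $V$ is geometric, the equations exist because $H(V)$ is finite dimensional.

Conversely, suppose that the equations exist. By induction on the total order, the derivatives $\theta^af$ span a finite dimensional $\Ed$-space $H_f$. Let $\Sigma$ be the $W[1/p]$-span of the vectors $\psi^l(f)$ for $l\geq0$. Since $f$ is logarithmic, $\Sigma$ is finite dimensional and $\psi$ is injective on it. Hence $\psi(\Sigma)=\Sigma$.

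Let $H$ be the $\Ed$-span of the derivatives of $\Sigma$. It lies in a finite sum of spaces $\psi^l(H_f)$, so it is finite dimensional by Proposition \ref{prop: descent}. By Corollary \ref{cor: frobenius} it is stable under $\varphi$. Its $\E$-span is then a nonzero subobject of $D_V$, which is irreducible. So Proposition \ref{prop: embedded} applies. It shows that $V$ is geometric and that $H(V)\subset H$. The reverse inclusion is clear, so $H=H(V)$.

If $\psi(f)=f$, then $H=H_f$. When $d=1$, the dimension of $H_f$ is the least order of an equation for $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: all pieces}]
Let $V$ be a subquotient of the slope zero piece $V_0$ of $M$. Let $h$ be the rank of the part of $M$ with negative slopes. The determinant of this part has an integer slope $-a$. Multiply the Frobenius of $\wedge^hM$ and of $\wedge^{h+1}M$ by $p^a$. Both then have nonnegative slopes. Their unit-root parts are a sheaf $\chi$ of rank one and the sheaf $V_0\otimes\chi$. By Corollary \ref{cor: subquotients}, $\chi$ and $V\otimes\chi$ are geometric. So $H(\chi)$ and $H(V\otimes\chi)$ are finite dimensional.

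Conversely, if these spaces are finite dimensional, then $V$ is a subquotient of the slope zero piece of $M(V\otimes\chi)\otimes M(\chi)^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: no local-global}]
Place the given point at $\infty$, and let $t$ be the inverse of the affine coordinate. Put $U^i=1+t^ik[[t]]$. The id\`ele class group of $F$ is
\[ t^{\Z}\times U^1\times\prod_{v\neq\infty}\mathcal O_v^\times, \]
where $\mathcal O_v$ is the completed local ring at $v$. By class field theory we regard $\rho$ as a character of this group with values in $\Z_p^\times$.

Let $\Gamma$ be the profinite group of $k$-automorphisms $\gamma$ of $k[[t]]$ with $\gamma(t)\equiv t\bmod t^2$. Define $\rho_\gamma$ to be $\rho\circ\gamma$ on $U^1$, and to be $\rho$ on the other factors. At $v\neq\infty$, the local character of $\rho_\gamma$ is an unramified twist of that of $\rho$. At $\infty$, it is an unramified twist of the transport of that of $\rho$ by $\gamma$. So $\rho_\gamma$ is lisse on $U$ and has the first property in the theorem.

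The restrictions $\rho_\gamma|_{U^1}$ form an uncountable set. Otherwise, by Baire's theorem, the stabilizer of $\rho|_{U^1}$ in $\Gamma$ would be open. For some $i\geq2$ it would contain every $\gamma$ with $\gamma(t)\equiv t\bmod t^i$. As $\gamma$ runs over these automorphisms, $\gamma(1+t)/(1+t)$ runs over all of $U^i$. Then $\rho$ would be trivial on $U^i$, although it has infinite monodromy at $\infty$.

On the other hand, geometric characters have only countably many restrictions to $U^1$. Each of them is the unit-root part of an irreducible overconvergent $F$-isocrystal with $\overline{\Q}_p$-coefficients on an open subset of $\mathbb P^1_k$. After a constant twist, such an $F$-isocrystal has determinant of finite order \cite[Lemma 6.1]{Abe2}. By Abe's Langlands correspondence \cite[Theorem 4.2.2]{Abe}, the irreducible objects with determinant of finite order are in bijection with the cuspidal automorphic representations of the groups $GL_r$ over $F$ whose central character has finite order. There are countably many of these, and a constant twist does not change the action of inertia. Hence uncountably many of the $\rho_\gamma$ are not geometric.
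\end{proof}

\end{document}
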